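# Free entropy dimension of amalgamated free products beyond the hyperfinite case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown, Dykema and Jung computed the microstates free entropy dimension of a free product amalgamated over a hyperfinite algebra, under a regularity hypothesis. We prove an exact formula for $M*_{LH}LG$, where $M$ is arbitrary, $G$ is hyperbolic, and $H\le G$ is any finitely generated subgroup. More generally, $G$ may be hyperbolic relative to subgroups with vanishing first $L^2$-Betti number. We deduce that the microstates and non-microstates dimensions agree for all hyperlinear groups of this kind. We also show that the regularity hypothesis of Brown, Dykema and Jung cannot be removed: free entropy dimension is not additive for free tuples.

## 1. Introduction

### Previous results

Let $\delta_0$ be Voiculescu's microstates free entropy dimension and $\underline\delta_0$ its lower version. A tuple with microstates is *regular* if the two agree.

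The main theorem of Brown, Dykema and Jung [BDJ, Theorem 4.4] is as follows. Let $M_1,M_2$ embed in $R^\omega$ and let $B$ be a common hyperfinite subalgebra. Let $X_i\subset M_i$ be finite tuples containing a common generating tuple of $B$. Then, in $M_1*_BM_2$,

$$
\underline\delta_0(X_1)+\delta_0(X_2)-\delta_0(B)\le\delta_0(X_1,X_2)\le\delta_0(X_1)+\delta_0(X_2)-\delta_0(B).\tag{1}
$$

This gives an exact formula under two restrictions: $B$ is hyperfinite, and one of the tuples is regular.

For a finitely generated group $G$, write $\delta_0(G)$ for the dimension of a generating tuple of $\mathbb C[G]$, and $b_i(G)$ for the $L^2$-Betti numbers. By Biane–Capitaine–Guionnet [BCG] and Mineyev–Shlyakhtenko [MS], the non-microstates dimension $\delta^*$ satisfies

$$
\delta_0(G)\le\delta^*(G)=d(G):=1+b_1(G)-b_0(G)=\dim_{LG}Z^1(G,\ell^2G).
$$

Equality requires $G$ to be hyperlinear. It is known for hyperlinear groups with $b_1=0$, and for groups built from them by amalgamation over finitely generated amenable subgroups [BDJ].

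Shlyakhtenko [S1] suggested that equality should hold for all residually finite groups. For hyperlinear $G$, he bounded $\delta_0(G)$ below by the dimension of the closure of the $\mathbb C[G]$-valued cocycles. For one-ended groups that bound is $1$. The method extends to derivations satisfying analyticity or Lipschitz conditions [S1, D]. The later papers [J2, S2] give upper bounds.

### New results

Let $\mathcal C$ be the class of finitely generated groups that are hyperbolic relative to a finite, possibly empty, family of subgroups with $b_1=0$. It contains all hyperbolic groups. It also contains every finitely generated group with $b_1=0$, since a group is hyperbolic relative to itself. For $H\le G$ put

$$
Z(G,H)=\{c\in Z^1(G,\ell^2G):c|_H=0\},\qquad d(G,H)=\dim_{LG}Z(G,H).
$$

**Theorem A.** *Let $G\in\mathcal C$, let $u=(u_s)_{s\in S}$ be the unitaries of a finite generating set, and let $H\le G$ be any finitely generated subgroup. Let $M\supset LH$ be any tracial von Neumann algebra, and let $X$ be a finite self-adjoint tuple in $M$ whose unital algebra contains $\mathbb C[H]$. Then, in $M*_{LH}LG$,*

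$$
\delta_0(X,u)=\delta_0(X:u)+d(G,H),\qquad
\underline\delta_0(X,u)=\underline\delta_0(X:u)+d(G,H).\tag{2}
$$

Here $\delta_0(X:u)$ is the dimension of $X$ in the presence of $u$. No amenability or regularity is assumed.

**Theorem B.**

1. *Every hyperlinear $G\in\mathcal C$ is regular, and $\delta_0(G)=\delta^*(G)=1+b_1(G)-b_0(G)$.*
2. *Let $G=G_1*_HG_2$ be hyperlinear, where $G_1,G_2\in\mathcal C$ and $H$ is finitely generated with $b_1(H)=0$. Then $G$ is regular, and*
$$\delta_0(G)=\delta^*(G)=\delta_0(G_1)+\delta_0(G_2)-\delta_0(H).$$

Part 2 replaces amenability of $H$ by the hypothesis under which Lück computes $b_1(G)$ in the appendix to [BDJ]. Part 1 also covers amalgams with $b_1(H)>0$.

**Corollary C.**

1. *Let $G=F_m*_HF_n$, where $H$ has finite rank $r$ and is malnormal in both free groups. Then*
$$\delta_0(G)=m+n-r+b_2(G).$$
*The last term vanishes if $H_1(H;\mathbb Q)\to H_1(F_m;\mathbb Q)$ is injective.*
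2. *If $n,q\ge2$ and $w\in F_n$ is nontrivial and not a proper power, then $\delta_0(\langle x_1,\dots,x_n\mid w^q\rangle)=n-1/q$.*

The last theorem shows that the gap in (1) is real, already for $B=\mathbb C$.

**Theorem D.** *For each $n\ge2$ there are freely independent self-adjoint $n$-tuples $X,Y$ in $L(F_\infty)$ with*

$$
\delta_0(X)=\delta_0(Y)=n,\qquad \underline\delta_0(X)=\underline\delta_0(Y)=1,\qquad \delta_0(X,Y)=n+1 .
$$

Theorem D uses the recent isomorphism of the free group factors, due to OpenAI; see [S3] for a self-contained proof. The other results do not depend on it.

There are residually finite Kazhdan groups $H<G$ for which $G*_HG$ is not hyperlinear [N1, N2]. So $\delta_0(X:u)$ cannot be replaced by $\delta_0(X)$ in Theorem A, and hyperlinearity of the two factors would not suffice in Theorem B(2). We do not decide whether $\delta_0=\delta^*$ for every hyperlinear group.

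### Method

We exponentiate cocycles by a free diffusion, an idea of Guionnet and Shlyakhtenko [S1]. A general $\ell^2$-cocycle must first be truncated, and the truncated diffusion breaks the group relations.

To control this error we transport the noise along random paths that enclose bounded expected area (§3). The paths are modelled on Mineyev's bicombing [M]. They give a Gronwall inequality for the relations that is uniform in the truncation (§4).

The resulting deformations have first-order error only $o(r)$, compared with $O(r^2)$ in [S1]. A multiscale count shows that this suffices (§5). The matching upper bound (§6) uses iterated linearization in the spirit of Jung's rank theorem [J2].

## 2. Conventions

The norm $\|\cdot\|_2$ comes from the normalized trace, and for tuples we take the Euclidean sum. Let $\Gamma_k(\mathcal O)$ be the set of tuples of $k\times k$ matrices, subject to a fixed operator norm cutoff, whose law lies in $\mathcal O$. Let $K_\varepsilon$ denote the covering number by open $\varepsilon$-balls. Put

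$$
\mathbb K_\varepsilon(X)=\inf_{\mathcal O}\limsup_{k}k^{-2}\log K_\varepsilon(\Gamma_k(\mathcal O)),
$$

where $\mathcal O$ runs over the open neighborhoods of the law of $X$. By Jung's covering formula (see [BDJ, §2]),

$$\delta_0(X)=\limsup_{\varepsilon\to0}\mathbb K_\varepsilon(X)/|\log\varepsilon|.$$

Replacing both upper limits by lower limits gives $\underline\delta_0(X)$. Both dimensions depend only on the tracial $*$-algebra generated by $X$.

To define $\mathbb K_\varepsilon(X:u)$, $\delta_0(X:u)$ and $\underline\delta_0(X:u)$, project the microstates of $(X,u)$ to the $X$ coordinates. For $u$ we use unitary microstates $U\in\mathrm U(k)^S$. By polar decomposition, this changes $\varepsilon$ by at most a bounded factor. For a word $\gamma$, we write $\bar\gamma$ for its value in $G$ and $\gamma(U)$ for its value at $U$.

GUE matrices are normalized by $\mathbb E\operatorname{tr}T^2=1$. We use three standard facts.

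**(F1) Asymptotic freeness** [V2]. Suppose norm-bounded deterministic tuples converge in law. Together with independent GUE matrices, they converge in law, in probability, to their limit together with a free semicircular family. The GUE norms are bounded with probability tending to $1$.

**(F2) Small balls.** Let $T$ be a tuple of independent GUE matrices, and let $B$ be a real-linear map with at least $m$ singular values $\ge1/2$. Then for every $y$ and every $\rho>0$,

$$\mathbb P(\|BT-y\|_2\le\rho)\le e^{2k^2}\rho^m.$$

Indeed, the event forces a standard Gaussian vector $\xi\in\mathbb R^m$ into a ball of radius $2\rho k$ about some $y'$. Apply Markov's inequality to $\mathbb E e^{-|\xi-y'|^2/(2\rho^2)}\le\rho^m$.

**(F3) Singular values.** Let $a$ be a finite matrix over the real group ring of $F(S)$. Let $\lambda(a)$ be the corresponding left convolution operator on copies of $\ell^2G$. Let $a_U$ act on tuples of self-adjoint matrices by replacing each word $\gamma$ with $\operatorname{Ad}\gamma(U)$.

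As the law of $U$ tends to that of $u$, the eigenvalue counting measure of $|a_U|$, divided by $k^2$, tends weakly to the spectral measure of $|\lambda(a)|$. The latter is taken for the trace $\operatorname{Tr}$ that computes von Neumann dimension. This follows by taking moments, since $\operatorname{Ad}V$ has trace $k^2|\operatorname{tr}V|^2$.

## 3. Random paths of bounded area

Let $G$ be finitely generated and hyperbolic relative to $P_1,\dots,P_m$. For a finite generating set $S$ put

$$F=F(S)*P_1*\dots*P_m,$$

with quotient map $\gamma\mapsto\bar\gamma$ onto $G$. Lengths $|\cdot|$ in $F$ and $G$ refer to the alphabet $S^{\pm1}\sqcup\bigsqcup_i(P_i\setminus\{e\})$. Let $\hat d$ be the corresponding metric on $G$, and let $d_S\ge\hat d$ be the ordinary word metric.

We use the following results of Osin [O, Theorems 1.1, 1.5 and 3.26]. The $P_i$ are finitely generated, and for a suitable $S$:

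* The kernel of $F\to G$ is normally generated by a finite set $\mathcal R$, and $\operatorname{Area}(\gamma)\le C|\gamma|$ on this kernel. Here $\operatorname{Area}(\gamma)$ is the least number of conjugates of elements of $\mathcal R^{\pm1}$ with product $\gamma$.
* There is an integer $\nu\ge1$ such that every vertex on one side of a $\hat d$-geodesic triangle is within $d_S$-distance $\nu$ of a vertex on one of the other sides.

On each fiber of $F\to G$, the function $\operatorname{Area}(\gamma'\gamma^{-1})$ is a metric, and left multiplication preserves these metrics. For finitely supported probability measures on one fiber, let $\mathsf W$ be the associated Wasserstein distance. That is, $\mathsf W$ is the least expected area over all couplings.

**Lemma 1.** *There are a constant $C$ and finitely supported probability measures $\mu_g$ on the fibers over $g\in G$ such that*

$$\mathsf W(\alpha\mu_{\bar\alpha^{-1}g},\mu_g)\le C|\alpha|\qquad(\alpha\in F,\ g\in G).$$

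*Proof.* Put $L=100\nu$ and define the level of $y\in G$ by $\ell(y)=\lfloor |y|/L+1/2\rfloor$. Fix a $\hat d$-geodesic $e=y_0,y_1,\dots,y_{|y|}=y$. If $\ell(y)=j+1\ge1$, put

$$\Pi(y)=\{x:\ d_S(x,y_t)\le\nu\text{ for some }t\ge0\text{ with }|t-jL|\le\nu\}.$$

Every $x\in\Pi(y)$ satisfies $\hat d(x,y_{jL})\le2\nu$. Hence $\ell(x)=j$ and $\hat d(x,y)\le2L$. The sizes $|\Pi(y)|$ are bounded by a constant $N_0$, since $S$ is finite.

Consider the Markov chain that jumps from $y$ to a uniform point of $\Pi(y)$, and from level $0$ jumps to $e$ and stops. Label each possible jump $y\to x$ by a fixed lift of $y^{-1}x$ to $F$ of length at most $2L$. Let $\mu_{y^{-1}}$ be the law of the product of the labels for the chain started at $y$.

Write $(y|y')=\frac12(|y|+|y'|-\hat d(y,y'))$. Call $(y,y')$ *good* if both points have the same level $j$ and $(y|y')\ge(j-\frac34)L$.

Suppose $(y,y')$ is good of level $j\ge1$. Every vertex of a geodesic from $y$ to $y'$ has length at least $(y|y')$. It is therefore at distance at least $L/4>\nu$ from $y_{(j-1)L}$. By thinness of triangles, $y_{(j-1)L}$ is within $d_S$-distance $\nu$ of some $y'_t$, and necessarily $|t-(j-1)L|\le\nu$. Thus

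$$y_{(j-1)L}\in\Pi(y)\cap\Pi(y').$$

It follows that any $x\in\Pi(y)$ and $x'\in\Pi(y')$ satisfy $\hat d(x,x')\le6\nu$ and $(x|x')\ge(j-1)L-5\nu$. So $(x,x')$ is again good. Two independent chains started at a good pair therefore meet with conditional probability at least $N_0^{-2}$ at each step. Their meeting time has mean at most $N_0^2$.

Now let $\alpha$ be a letter and $y'=y\bar\alpha$. If $y,y'$ have the same level, the pair is good. Otherwise suppose that $\ell(y')=j+1$ and $\ell(y)=j$, the other case being symmetric. The Gromov product is $1$-Lipschitz in each variable, so every $x'\in\Pi(y')$ satisfies

$$(y|x')\ge(y'|y'_{jL})-1-2\nu=jL-1-2\nu .$$

Hence one step of the second chain produces a good pair.

From the good pair, run the chains independently until they meet, and together afterwards. Let $\gamma,\gamma'$ be the resulting products of labels. Their common final part cancels in $\alpha\gamma'\gamma^{-1}$. This element has expected length at most $1+2L+4LN_0^2$, and hence bounded expected area.

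Taking $y=g^{-1}$ proves the lemma for letters. The general case follows from the triangle inequality and left invariance. ∎

## 4. Integrating cocycles

Let $\Omega$ be a countable set with a free action of a group $G$. Let $\mathcal N$ be the von Neumann algebra generated by a free standard semicircular family $(z_{\omega,j})_{\omega\in\Omega,\,j\ge1}$. It carries the action $\sigma_g(z_{\omega,j})=z_{g\omega,j}$. For $\xi\in\ell^2_{\mathbb R}\Omega$ put

$$z(\xi)=\sum_\omega\xi(\omega)z_{\omega,1},\qquad\text{so that}\quad \|z(\xi)\|_2=\|\xi\|,\quad\|z(\xi)\|=2\|\xi\|.$$

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. A *unitary cocycle* is a map $w:G\to\mathrm U(\mathcal N^{\mathcal U})$ with $w_{gg'}=w_g\sigma_g(w_{g'})$. A family $(w^r)_{0<r\le1}$ of unitary cocycles is *tangent* to $c\in Z^1(G,\ell^2_{\mathbb R}\Omega)$ if, for every $g$,

$$\|w^r_g-1-irz(c(g))\|_2=o(r)\qquad(r\to0).$$

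By the cocycle identities, it suffices to check this on generators.

**Proposition 2.** *Let $G$ be as in §3. Suppose that $c\in Z^1(G,\ell^2_{\mathbb R}\Omega)$ restricts to a coboundary on each $P_i$. Then there is a family $(w^r)$ tangent to $c$ such that $w^r_g=1$ whenever $c(g)=0$.*

*Proof.* **Step 1: parameters.** Let $I=S\sqcup\{1,\dots,m\}$. Put $b_s=c(s)$ for $s\in S$, and choose real $b_i$ with $c(p)=b_i-pb_i$ for $p\in P_i$.

Each $v\in\mathrm U(\mathcal N)^I$ defines a homomorphism $\pi_v:F\to\mathrm U(\mathcal N\rtimes G)$ by

$$\pi_v(s)=v_su_s,\qquad \pi_v(p)=v_iu_pv_i^*\quad(p\in P_i).$$

Write $\pi_v(\gamma)=w_\gamma u_{\bar\gamma}$ with $w_\gamma\in\mathrm U(\mathcal N)$. Define the defect $D\geq0$ of $v$ by $D^2=\sum_{\rho\in\mathcal R}\|w_\rho-1\|_2^2$. Then

$$\|w_\gamma-w_{\gamma'}\|_2\le D\operatorname{Area}(\gamma'\gamma^{-1})\qquad\text{if }\bar\gamma=\bar\gamma'.\tag{3}$$

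Each $\gamma\in F$ has a finite Fox expansion $(\epsilon_l,\gamma_l,a_l)_l$, with entries in $\{\pm1\}\times F\times I$, with the following property. If $v'_a=y_av_a$ for unitaries $y_a$, then

$$
\pi_{v'}(\gamma)=\Big(\prod_l\operatorname{Ad}\pi_v(\gamma_l)(y_{a_l}^{\epsilon_l})\Big)\pi_v(\gamma),
\qquad c(\bar\gamma)=\sum_l\epsilon_l\bar\gamma_lb_{a_l}.\tag{4}
$$

For $s$ take $(+,e,s)$. For $s^{-1}$ take $(-,s^{-1},s)$. For $p\in P_i$ take $(+,e,i),(-,p,i)$. For a word, concatenate these lists, multiplying each middle entry on the left by the preceding prefix.

**Step 2: a free random walk.** Fix $0<r\le1$, an integer $N\ge1$ and a finite set $\Omega_0\subset\Omega$. Put $h=r^2/N$. No constant below depends on $r$, $N$, $\Omega_0$ or the time $j$.

Fix an equivariant map $\omega\mapsto g_\omega$ from $\Omega$ to $G$, and write $\mu_\omega=\mu_{g_\omega}$. Let $\mathcal N_j$ be the $G$-invariant algebra generated by the $z_{\omega,i}$ with $i\le j$.

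Start with $v(0)=1$. Suppose $v=v(j-1)$ has entries in $\mathcal N_{j-1}$, and let $w_\gamma\in\mathcal N_{j-1}$ be the associated unitaries. For a finitely supported probability measure $\mu$ on $F$ put

$$\varphi_\omega(\mu)=\sum_\gamma\mu(\gamma)\,w_\gamma z_{\omega,j}w_\gamma^* .$$

Define

$$
Y_a(j)=\sum_{\omega\in\Omega_0}b_a(\omega)\varphi_\omega(\mu_\omega),\qquad
v_a(j)=e^{i\sqrt h\,Y_a(j)}v_a(j-1).
$$

Let $E$ be the conditional expectation onto $\mathcal N_{j-1}$. By freeness,

$$E\varphi_\omega(\mu)=0,\qquad E\big(\varphi_\omega(\mu)\varphi_{\omega'}(\mu')\big)=0\quad(\omega\ne\omega').\tag{5}$$

For any unitaries $x_\omega\in\mathcal N_{j-1}$, the elements $x_\omega z_{\omega,j}x_\omega^*$ again form a free semicircular family. Indeed, they are free over $\mathcal N_{j-1}$, and $E$ equals $\tau$ on the algebra generated by each one. Taking convex combinations gives

$$\Big\|\sum_\omega\xi(\omega)\varphi_\omega(\mu'_\omega)\Big\|\le2\|\xi\|\tag{6}$$

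for finitely supported real $\xi$ and any measures $\mu'_\omega$. Finally, the cocycle identity and (3) give

$$
\operatorname{Ad}\pi_v(\alpha)\varphi_\omega(\mu)=\varphi_{\bar\alpha\omega}(\alpha\mu),\qquad
\|\varphi_\omega(\mu)-\varphi_\omega(\mu')\|_2\le2D\,\mathsf W(\mu,\mu').\tag{7}
$$

**Step 3: the relations survive.** Fix $\gamma\in F$ and its Fox expansion. Constants may now depend on $\gamma$. Put

$$
\xi_l=\epsilon_l\bar\gamma_l(1_{\Omega_0}b_{a_l}),\qquad
Z_l=\epsilon_l\operatorname{Ad}\pi_v(\gamma_l)Y_{a_l}(j),\qquad
Z_l^0=\sum_\omega\xi_l(\omega)\varphi_\omega(\mu_\omega).
$$

By (7), $Z_l=\sum_\omega\xi_l(\omega)\varphi_\omega(\gamma_l\mu_{\bar\gamma_l^{-1}\omega})$. Lemma 1, the orthogonality in (5), and (6) and (7) therefore give

$$\|Z_l-Z_l^0\|_2\le CD,\qquad \|Z_l\|,\ \|Z_l^0\|\le C.\tag{8}$$

Set $c_{\Omega_0}(\gamma)=\sum_l\xi_l$. By (4), this vector tends to $c(\bar\gamma)$ as $\Omega_0\uparrow\Omega$. For $Z=\sum_lZ_l$, (5) and (8) give

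$$\|Z\|_2\le\|c_{\Omega_0}(\gamma)\|+CD.$$

By (5), the expression

$$E(Z_l^0Z_{l'}^0)=\sum_\omega\xi_l(\omega)\xi_{l'}(\omega)E\big(\varphi_\omega(\mu_\omega)^2\big)$$

is symmetric in $l,l'$. So $E[Z_l^0,Z_{l'}^0]=0$. By (8), the element $Q=\sum_{l<l'}E[Z_l,Z_{l'}]$ satisfies $\|Q\|_2\le CD$. Also $\tau(Q)=0$.

By (4), the new value of $w_\gamma$ is

$$
w'_\gamma=\Big(\prod_le^{i\sqrt hZ_l}\Big)w_\gamma
=\Big(1+i\sqrt hZ-\frac h2Z^2-\frac h2\sum_{l<l'}[Z_l,Z_{l'}]+O(h^{3/2})\Big)w_\gamma ,
$$

with the error in operator norm. Since $EZ=0$ and $\|w-1\|_2^2=2-2\operatorname{Re}\tau(w)$ for unitary $w$,

$$
\begin{aligned}
\|w'_\gamma-1\|_2^2-\|w_\gamma-1\|_2^2
&=h\operatorname{Re}\tau(Z^2w_\gamma)+h\operatorname{Re}\tau(Q(w_\gamma-1))+O(h^{3/2})\\
&\le Ch\big(\|c_{\Omega_0}(\gamma)\|^2+D^2+D\|w_\gamma-1\|_2+\sqrt h\big).
\end{aligned}\tag{9}
$$

Let $D_j$ be the defect of $v(j)$, and put $\theta=\sqrt h+\sum_{\rho\in\mathcal R}\|c_{\Omega_0}(\rho)\|^2$. Summing (9) over $\mathcal R$ gives

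$$D_j^2\le(1+Ch)D_{j-1}^2+Ch\theta,\qquad D_0=0.$$

Since $Nh\le1$, we get $\max_{j\le N}D_j^2\le C\theta$. This tends to $0$ as $N\to\infty$ and $\Omega_0\uparrow\Omega$. Summing (9) over $j$ now shows that, in the same limit,

$$\|w_\gamma(N)-1\|_2\to0\qquad\text{whenever }c(\bar\gamma)=0.\tag{10}$$

**Step 4: tangency.** By (6),

$$v_a(j)-1=i\sqrt h\sum_{q\le j}Y_a(q)v_a(q-1)+O(r^2)$$

in operator norm. The summands are martingale differences, hence orthogonal. So $\|v_a(j)-1\|_2\le Cr$ for all $j\le N$.

Each $\mu_\omega$ has finite support. Consequently, at every time $j$,

$$\|\varphi_\omega(\mu_\omega)-z_{\omega,j}\|_2\le\min(2,C_\omega r).$$

For $s\in S$ put $\beta_s(r)^2=\sum_\omega b_s(\omega)^2\min(2,C_\omega r)^2$. By dominated convergence, $\beta_s(r)\to0$ as $r\to0$. The elements

$$Y_s(j)v_s(j-1)-\sum_\omega b_s(\omega)z_{\omega,j}$$

are martingale differences, of $2$-norm at most $Cr+\beta_s(r)+\|1_{\Omega\setminus\Omega_0}b_s\|$. With $z'_\omega=N^{-1/2}\sum_{j\le N}z_{\omega,j}$, it follows that

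$$
\Big\|v_s(N)-1-ir\sum_\omega b_s(\omega)z'_\omega\Big\|_2\le r\big(Cr+\beta_s(r)+\|1_{\Omega\setminus\Omega_0}b_s\|\big).\tag{11}
$$

An orthogonal transformation of the index $j$ induces a trace-preserving $G$-equivariant automorphism of $\mathcal N$ taking each $z'_\omega$ to $z_{\omega,1}$. Apply it to $v(N)$.

Now let $\Omega_0$ increase to $\Omega$ with $N$, and pass to the ultrapower. We obtain a unitary cocycle $w^r$ of $F$. By (10), it descends to $G$ and equals $1$ wherever $c$ vanishes. By (11), the family $(w^r)$ is tangent to $c$. ∎

Let $H\le G$ be finitely generated groups. Call $(G,H)$ **flexible** if the following holds for every free $G$-set $\Omega$ with finitely many orbits. Among the cocycles $G\to\ell^2_{\mathbb R}\Omega$ vanishing on $H$, those that admit a tangent family with $w^r|_H=1$ are dense.

**Lemma 3.** *Let $G$ be finitely generated, let $H\le G$, and let $P_1,\dots,P_m\le G$ be finitely generated with $b_1(P_i)=0$. The cocycles in $Z(G,H)$ that are coboundaries on every $P_i$ are dense in $Z(G,H)$. The same holds for real cocycles.*

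*Proof.* Evaluation on generators makes $\mathcal E=\bigoplus_iZ^1(P_i,\ell^2G)$ a Hilbert $LG$-module of finite dimension. Since $b_1(P_i)=0$, the coboundary map $\partial:(\ell^2G)^m\to\mathcal E$ has dense range.

Let $e_t=1_{[0,t]}(\partial\partial^*)$. Then $\operatorname{Tr}e_t\to0$ as $t\downarrow0$, and $\ker e_t\subset\operatorname{ran}\partial$. Let $T:Z(G,H)\to\mathcal E$ be restriction. The submodules $\ker(e_tT)$ have codimension at most $\operatorname{Tr}e_t$, so their union is dense. For real cocycles, take real parts. ∎

**Proposition 4.**

1. *If $G\in\mathcal C$, then $(G,H)$ is flexible for every finitely generated $H\le G$.*
2. *Let $G=G_1*_HG_2$, with $G_i\in\mathcal C$ and $H$ finitely generated with $b_1(H)=0$. Then $(G,\{e\})$ is flexible.*

*Proof.* For (1), apply Lemma 3 on each orbit of $\Omega$, and then Proposition 2.

For (2), by Lemma 3 it suffices to treat a cocycle $c$ that is a coboundary on $H$ and on all peripheral subgroups of $G_1$ and $G_2$. Write $c(g)=c'(g)+b-gb$ with $c'|_H=0$.

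Apply Proposition 2 to $c'|_{G_i}$, regarding $\Omega$ as a free $G_i$-set. For each $r$, the two resulting unitary cocycles take values in the same algebra $\mathcal N^{\mathcal U}$, and both equal $1$ on $H$. By the universal property of the amalgam, they extend to a unitary cocycle $w^r$ of $G$.

This family is tangent to $c'$. Hence $e^{irz(b)}w_g^r\sigma_g(e^{-irz(b)})$ is tangent to $c$. ∎

## 5. The lower bound

In this section and the next, $H\le G$ are arbitrary finitely generated groups. Let $M,X,u$ be as in Theorem A, and put $d=d(G,H)$.

**Proposition 5.** *If $(G,H)$ is flexible, then both inequalities "$\ge$" in (2) hold.*

*Proof.* **Step 1: linear algebra.** Regard $Z(G,H)$ as a subspace of $(\ell^2G)^S$, with orthogonal projection $P$. This projection commutes with right translations and with complex conjugation. So it is a matrix of left convolutions by real functions $p_{st}\in\ell^2G$, and each column $(p_{st})_s$ lies in $Z(G,H)$.

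Thus $p$ defines a cocycle with values in $\ell^2_{\mathbb R}\Omega$, where $\Omega=G\times S$. It vanishes on $H$, and $\|p\|^2=\sum\|p_{st}\|^2=d$.

Put $C_0=\sqrt{|S|}+1$ and $C_1=4+2C_0$, and fix $0<\eta<1/C_1$. Choose a finitely supported real matrix $b=(b_{st})$ with $\|b-p\|\le\eta$. Regard its rows $b_s$ as vectors in $\ell^2\Omega$.

By flexibility, some cocycle within $\eta$ of $p$ has a tangent family that is trivial on $H$. So there is $r_0>0$ such that for every $0<r\le r_0$ there is a unitary cocycle $w$ with

$$w|_H=1,\qquad\|(w_s-1-irz(b_s))_s\|_2<3\eta r,\qquad\|(w_s-1)_s\|_2<C_0r.\tag{12}$$

Choose a word $\tilde g$ for each $g\in G$, and define

$$(b_UT)_s=\sum_{t,g}b_{st}(g)\,\tilde g(U)T_t\,\tilde g(U)^*.$$

Let $f=P\wedge1_{[0,1/2]}(|\lambda(b)|)$. Then $\eta\ge\|(P-\lambda(b))f\|_2\ge\frac12\|f\|_2$, so $\operatorname{Tr}f\le4\eta^2$. Therefore

$$\operatorname{Tr}1_{(1/2,\infty)}(|\lambda(b)|)\ge d-4\eta^2.$$

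By (F3), for all sufficiently accurate microstates $U$,

$$b_U\text{ has at least }(d-5\eta^2)k^2\text{ singular values }\ge1/2.\tag{13}$$

**Step 2: one random move.** Fix $0<r\le r_0$, $\theta>0$, and an open neighborhood $\mathcal O$ of the law of $(X,u)$. We claim that there is a neighborhood $\mathcal O'$ with the following property for all large $k$. For every $(A,U)\in\Gamma_k(\mathcal O')$ there are a random $U'\in\mathrm U(k)^S$ and a GUE tuple $T$ such that, with probability at least $1-\theta$,

$$
(A,U')\in\Gamma_k(\mathcal O),\qquad\|U'U^*-1-ir\,b_UT\|_2\le3\eta r,\qquad\|U'-U\|_2\le C_0r.\tag{14}
$$

Products of tuples are taken coordinatewise.

Let $\mathcal Z$ be generated by the $z_{(e,t),j}$. Then $\mathcal N\rtimes G=LG*\mathcal Z$, and

$$\mathcal P:=M*_{LH}(\mathcal N\rtimes G)=(M*_{LH}LG)*\mathcal Z.$$

Take $w$ as in (12). The representation $g\mapsto w_gu_g$ in $\mathcal P^{\mathcal U}$ agrees with $g\mapsto u_g$ on $H$. For $g\notin H$, the element $w_gu_g$ is represented by a sequence in $\mathcal Nu_g$, and each term has zero expectation onto $LH$. So this representation generates a copy of $LG$ that is free from $M$ over $LH$. Hence $(X,(w_su_s)_s)$ has the same law as $(X,u)$.

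Pass to representatives and apply Kaplansky density. We find self-adjoint polynomials $q_s$ in the variables

$$z_{(g,t),j}=u_gz_{(e,t),j}u_g^*$$

such that $(X,(e^{iq_s}u_s)_s)$ has law in $\mathcal O$, and the two inequalities in (12) hold with $e^{iq_s}$ in place of $w_s$.

In $q_s$, replace $z_{(g,t),j}$ by $\tilde g(U)T_{t,j}\tilde g(U)^*$, where the $T_{t,j}$ are independent GUE matrices. Call the result $Q_s$, and put $U'_s=e^{iQ_s}U_s$ and $T=(T_{t,1})_t$.

By (F1), the probability of (14) tends to $1$ along every sequence $(A,U)$ with $k\to\infty$ and law tending to that of $(X,u)$. If the claim failed, shrinking $\mathcal O'$ would produce a sequence contradicting this.

**Step 3: many scales.** Put $r_j=r_0\eta^j$, and fix $n\geq1$ and a neighborhood $\mathcal O_n$. Choose $\mathcal O_{n-1},\dots,\mathcal O_0$ successively by Step 2, using $r=r_j$, target $\mathcal O_{j+1}$ and $\theta=1/(2n)$. Take them small enough for (13) to hold.

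Let $k$ be large and $(A,U^0)\in\Gamma_k(\mathcal O_0)$. Perform the moves $U^0\to U^1\to\dots\to U^n$ with fresh GUE matrices each time. All moves satisfy (14) with probability at least $1/2$.

Fix a tuple $V$. Suppose that all moves satisfy (14) and that $\|U^n-V\|_2<r_n$. Then for each $j<n$,

$$\|U^{j+1}-V\|_2\le r_n+C_0\sum_{l>j}r_l\le(1+2C_0)\eta r_j.$$

By (14), the GUE tuple $T^j$ used in the move from $U^j$ must put $b_{U^j}T^j$ in a ball of radius $C_1\eta$. The center of this ball depends only on $V$ and $U^j$. By (13) and (F2), the conditional probability of this, given successful earlier moves, is at most $e^{-\kappa k^2}$, where

$$\kappa=(d-5\eta^2)\log\frac1{C_1\eta}-2 .$$

So the probability that all moves succeed and end in a given $r_n$-ball is at most $e^{-n\kappa k^2}$. Consequently, the fiber of $\Gamma_k(\mathcal O_n)$ over $A$ has $r_n$-covering number at least $\frac12e^{n\kappa k^2}$.

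Let $r_{n+1}<\varepsilon\le r_n$. Apply this bound to each $A$ in a maximal $2\varepsilon$-separated subset of the projection of $\Gamma_k(\mathcal O_0)$. No open $\varepsilon$-ball meets two of these fibers. Since $\mathcal O_n$ was arbitrary,

$$\mathbb K_\varepsilon(X,u)\ge\mathbb K_{2\varepsilon}(X:u)+n\kappa .$$

The estimate holds for every large $k$, so the same inequality holds with lower limits in $k$.

As $\varepsilon\to0$, we have $n/|\log\varepsilon|\to1/|\log\eta|$. As $\eta\to0$, we have $\kappa/|\log\eta|\to d$. This proves both inequalities. ∎

## 6. The upper bound

**Proposition 6.** *Both inequalities "$\le$" in (2) hold for all finitely generated $H\le G$.*

*Proof.* The space $Z(G,H)\subset(\ell^2G)^S$ is the common kernel of the Fox derivatives of all words $\gamma\in F(S)$ with $\bar\gamma\in H$.

Fix $\theta>0$. By normality of the trace, there are a finite set $\mathcal W$ of such words, with Fox matrix $J$, and a number $0<a<1$ such that

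$$\operatorname{Tr}1_{[0,a]}(|\lambda(J)|)<d+\theta.$$

By (F3), for sufficiently accurate $U$, the spectral subspace $\mathcal V_U$ of $|J_U|$ for $[0,a]$ has dimension at most $(d+\theta)k^2$.

For $\gamma\in\mathcal W$, write $u_{\bar\gamma}=q_\gamma(X)$ with $q_\gamma$ a polynomial. Given $\varepsilon$, take $\mathcal O$ so small that the dimension bound holds and $\|\gamma(U)-q_\gamma(A)\|_2\le\varepsilon$ on $\Gamma_k(\mathcal O)$.

Fix an $\varepsilon$-ball in the $A$ coordinates. Let $\mathcal D$ be the set of $U$ occurring in $\Gamma_k(\mathcal O)$ above this ball. Polynomials are $\|\cdot\|_2$-Lipschitz on norm-bounded sets, so

$$\|\gamma(U')-\gamma(U)\|_2\le C\varepsilon\qquad(U,U'\in\mathcal D,\ \gamma\in\mathcal W).\tag{15}$$

*Claim.* For $0<\eta<1/7$ there are $r_1\in(0,1)$ and $C_2\ge1$, independent of $k$ and $\varepsilon$, with the following property. If $C_2\varepsilon\le r\le r_1$, every subset of $\mathcal D$ of diameter at most $r$ is a union of at most

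$$2^{k^2}(5/\eta)^{(d+\theta)k^2}$$

sets of diameter at most $7\eta r$.

To prove the claim, fix $U$ in the subset. Write any other point as $U'=e^{iT}U$, with $T$ self-adjoint and $\|T\|_2\le2r$. Cut the spectrum at $\pm\sqrt r$ to write $T=T'+T''$, where

$$\|T'_s\|\le\sqrt r,\qquad\operatorname{rank}T''_s\le4rk.$$

The matrices $E_\gamma=(\gamma(U')-\gamma(e^{iT'}U))\gamma(U)^*$ have rank at most $Crk$ and $2$-norm at most $Cr$. Taylor expansion gives

$$\gamma(e^{iT'}U)\gamma(U)^*=1+i(J_UT')_\gamma+O(r^{3/2})$$

in $2$-norm. By (15), if $r_1$ is small and $C_2$ is large, then

$$\|iJ_UT'+E\|_2\le C(\varepsilon+r^{3/2})\le a\eta r/2.\tag{16}$$

The tuples $(T'',E)/r$ are bounded in $2$-norm and have entries of rank at most $Crk$. They can be covered by $\exp(C'rk^2)$ balls of radius $a\eta$, with $C'$ independent of $r$ and $k$. To see this, factor a matrix of rank at most $q$ as a $k\times q$ isometry times a $q\times k$ matrix. Then use volumetric nets for the two factors, in operator norm and $2$-norm respectively. For small $r_1$, the number of balls is at most $2^{k^2}$.

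The components of $T'$ in $\mathcal V_U$ can be covered by $(5/\eta)^{(d+\theta)k^2}$ balls of radius $\eta r$.

Suppose two points fall in the same ball for both covers. Their $T''$ differ by at most $2\eta r$, as do the $\mathcal V_U$-components of their $T'$. By (16), their values of $J_UT'$ differ by at most $3a\eta r$. So the $\mathcal V_U^\perp$-components of $T'$ differ by at most $3\eta r$. Since $T\mapsto e^{iT}$ is $1$-Lipschitz in $2$-norm, the claim follows.

Now cover $\mathrm U(k)^S$ by $(C/r_1)^{2|S|k^2}$ sets of diameter at most $r_1$. After at most $1+|\log\varepsilon|/|\log7\eta|$ applications of the claim, $\mathcal D$ is covered by sets of diameter at most $C_2\varepsilon$. Hence

$$
\mathbb K_{(C_2+2)\varepsilon}(X,u)\le\mathbb K_\varepsilon(X:u)
+\frac{\log2+(d+\theta)\log(5/\eta)}{|\log7\eta|}\,|\log\varepsilon|+O(1).
$$

The same holds with lower limits in $k$. Divide by $|\log\varepsilon|$, and let $\varepsilon$, then $\eta$, then $\theta$ tend to $0$. ∎

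## 7. Proofs of Theorems A and B and Corollary C

**Theorem A** follows from Propositions 4(1), 5 and 6. ∎

**Theorem B.** In both cases $(G,\{e\})$ is flexible by Proposition 4. Apply Propositions 5 and 6 with the trivial subgroup, $M=\mathbb C$ and $X=(1)$.

Since $G$ is hyperlinear, microstates of any given accuracy exist in every sufficiently large size. So $\delta_0(X:u)=\underline\delta_0(X:u)=0$. Therefore

$$\delta_0(G)=\underline\delta_0(G)=d(G),$$

and $d(G)=\delta^*(G)$ by [MS].

For any amalgam $G=G_1*_HG_2$ of finitely generated groups, $Z^1(G,\ell^2G)$ is the kernel of

$$
Z^1(G_1,\ell^2G)\oplus Z^1(G_2,\ell^2G)\to Z^1(H,\ell^2G),\qquad(c_1,c_2)\mapsto c_1|_H-c_2|_H.\tag{17}
$$

The three modules have dimensions $d(G_1)$, $d(G_2)$ and $d(H)$. So whenever (17) has dense range,

$$d(G)=d(G_1)+d(G_2)-d(H).$$

The range contains all coboundaries, and these are dense if $b_1(H)=0$. Applying part (1) to $G_1$, $G_2$ and $H$ completes part (2). ∎

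**Corollary C.** In (1), $G$ is hyperbolic and $H$ is quasiconvex in $G$ [KM]. By Wise's quasiconvex hierarchy theorem [W], $G$ is virtually special. It is therefore residually finite, and so hyperlinear.

The group $G$ has a finite two-dimensional classifying space with Euler characteristic $\chi=1-m-n+r$. Theorem B and the identity $\chi=b_0-b_1+b_2$ give the formula.

Suppose the map on $H_1$ is injective. The Fox matrix of a basis of $H$ in $F_m$ then has an $r\times r$ submatrix whose augmentation has nonzero determinant. Choose a prime $p$ not dividing this determinant.

For each finite $p$-group quotient $Q$ of $F_m$, the submatrix is invertible over the local ring $\mathbb F_p[Q]$, and hence over $\mathbb C[Q]$. Free groups are residually $p$. So, by Lück's approximation theorem [L], the submatrix has dense range on $(\ell^2F_m)^r$, and hence on $(\ell^2G)^r$. Thus (17) has dense range and $d(G)=m+n-r$.

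The groups in (2) are hyperbolic and residually finite [W]. They are infinite and have $b_1=n-1-1/q$ [DL]. Apply Theorem B(1). ∎

## 8. Failure of additivity

We use three cited results.

* $L(F_N)\cong L(F_2)$ for all integers $N\ge2$ [S3].
* A corner of trace $1/m$ in $L(F_N)$ is isomorphic to $L(F_{1+m^2(N-1)})$ [V1].
* If $a,b$ are free semicircular elements, a generating tuple of the algebra $M_m(\mathbb C)\otimes\mathbb C\langle a,b\rangle$ has $\delta_0=1+m^{-2}$. This is a case of Jung's matrix amplification formula [J1, Lemma 3.1 and Corollary 3.2], also used in [BDJ, §5].

Fix $n\ge2$. Let $\zeta_1,\zeta_2,\dots$ be free standard semicircular $n$-tuples. Put $\mathcal L_j=W^*(\zeta_1,\dots,\zeta_j)$ and $\mathcal L=\bigvee_j\mathcal L_j\cong L(F_\infty)$.

Let $\mathcal B$ be the space of $n$-tuples of self-adjoint contractions in $\mathcal L$. It is complete for $\|\cdot\|_2$. The tuples of strict contractions lying in some $\mathcal L_j$ are dense in it. Using the norm cutoff $2$, put

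$$f_X(l)=\frac{\mathbb K_{2^{-l}}(X)}{l\log2},\qquad\text{so that}\quad\delta_0(X)=\limsup_lf_X(l)\le n.$$

For fixed $l$, the function $X\mapsto f_X(l)$ is upper semicontinuous on $\mathcal B$, because it is an infimum over open neighborhoods of the law.

**Lemma 7.** *For each $\theta>0$, the tuples with $\delta_0(X)<1+\theta$ are dense in $\mathcal B$.*

*Proof.* Start with strict contractions $x_1,\dots,x_n\in\mathcal L_j$. For large $m$, approximate $x_1$ in $2$-norm by $\sum_it_ie_{ii}$. Here the $t_i\in(-1,1)$ are distinct, and $(e_{ii'})$ is a unital system of $m\times m$ matrix units in $\mathcal L_j$.

By the first two cited results, $e_{11}\mathcal L_je_{11}$ is generated by a free semicircular pair $a,b$. So $\mathfrak A=M_m(\mathbb C)\otimes\mathbb C\langle a,b\rangle$ is weakly dense in $\mathcal L_j$. By Kaplansky density, we may perturb $x_2,\dots,x_n$ to self-adjoint strict contractions in $\mathfrak A$.

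Finally, replace $x_2$ by $px_2p+t(y+y^*)$, where $t>0$ is small and

$$p=1-e_{11}-e_{22},\qquad y=\sum_{i=2}^me_{1i}+e_{23}\otimes a+e_{24}\otimes b .$$

This moves $x_2$ by at most $2\sqrt{2/m}+2t\|y\|$ in $2$-norm, and it remains a contraction.

The unital algebra generated by the new tuple contains each $e_{ii}$, as a polynomial in the first entry. Cutting the second entry by these projections shows that it contains each $e_{1i}$, as well as $e_{23}\otimes a$ and $e_{24}\otimes b$. So it equals $\mathfrak A$, and the new tuple has dimension $1+m^{-2}$. ∎

**Lemma 8.** *Let $\theta>0$ and $l_0\ge1$. Every nonempty open subset of $\mathcal B$ contains a nonempty open set on which $f_X(l)>n-\theta$ for one fixed $l\ge l_0$.*

*Proof.* Choose a tuple $X^0$ of strict contractions in the given set, lying in some $\mathcal L_j$. Choose $t>0$ so that $X^1=X^0+t\zeta_{j+1}$ is also in the set.

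Let $X\in\mathcal B$ satisfy $\|X-X^1\|_2<\varepsilon$, and let $\mathcal O$ be an open neighborhood of its law. By Kaplansky density, there is a tuple of self-adjoint polynomial contractions $Q(\zeta_1,\dots,\zeta_N)$, with $N>j$, that has law in $\mathcal O$ and lies within $\varepsilon$ of $X^1$. Choose also a self-adjoint polynomial tuple $Q^0(\zeta_1,\dots,\zeta_j)$ within $\varepsilon$ of $X^0$.

Substitute independent GUE tuples $T_i$ for the $\zeta_i$, and truncate the spectra of $Q(T)$ to $[-1,1]$. With probability tending to $1$, the result lies in $\Gamma_k(\mathcal O)$ and within $2\varepsilon$ of

$$Q^0(T_1,\dots,T_j)+tT_{j+1}.$$

Condition on $T_1,\dots,T_j$ and apply (F2). The displayed tuple lies in a given $3\varepsilon$-ball with probability at most $e^{2k^2}(2\varepsilon/t)^{nk^2}$. Hence

$$\mathbb K_\varepsilon(X)\ge n\log\frac t{2\varepsilon}-2 .$$

Take $\varepsilon=2^{-l}$ with $l$ large. ∎

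**Proof of Theorem D.** We construct integers $l_1<l_2<\cdots$ and nonempty open sets $\mathcal B_j\subset\mathcal B$, starting from $\mathcal B_{-1}=\mathcal B_0=\mathcal B$, such that for $j\ge1$:

1. $\overline{\mathcal B_j}\subset\mathcal B_{j-2}$ and $\operatorname{diam}\mathcal B_j\le1/j$;
2. on $\mathcal B_j$, we have $f_X(l)>n-1/j$ for some $l\ge j$;
3. on $\mathcal B_j$, we have $f_X(l)<1+1/j$ for all $l_j\le l\le l_{j+1}$.

At stage $j$, use Lemma 8 to choose a nonempty open set $\mathcal B'_j$ satisfying conditions 1 and 2. By Lemma 7, choose $X_j\in\mathcal B'_j$ and $l_j>l_{j-1}$ such that $f_{X_j}(l)<1+1/j$ for all $l\ge l_j$.

If $j\ge2$, the interval $[l_{j-1},l_j]$ is now fixed. By upper semicontinuity, condition 3 for the index $j-1$ holds on an open neighborhood of $X_{j-1}$ in $\mathcal B'_{j-1}$. Take this neighborhood as $\mathcal B_{j-1}$, and continue.

By completeness, the sets with odd index intersect in a point $X$, and those with even index intersect in a point $Y$. Condition 2 gives $\delta_0(X)=\delta_0(Y)=n$. Condition 3 gives $\underline\delta_0(X),\underline\delta_0(Y)\le1$.

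By subadditivity, $\delta_0(X)=n$ forces $\delta_0(x_1)=1$ for the first entry $x_1$ of $X$. Then $\underline\delta_0(X)\ge\delta_0(x_1)=1$ by [BDJ, Lemma 2.3]. The same applies to $Y$.

Place $X$ and $Y$ in the two factors of $\mathcal L*\mathcal L\cong L(F_\infty)$. Taking products of covers gives

$$\mathbb K_{2\varepsilon}(X,Y)\le\mathbb K_\varepsilon(X)+\mathbb K_\varepsilon(Y).$$

By condition 3, $\min(f_X(l),f_Y(l))\le1+o(1)$, while the maximum is at most $n+o(1)$. So $\delta_0(X,Y)\le n+1$. The lower bound in (1), with $B=\mathbb C$, gives equality. ∎
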